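# Bondi mass loss without null infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bondi mass cannot increase in a four-dimensional globally hyperbolic spacetime satisfying the dominant energy condition. If an asymptotically hyperbolic end is later than an asymptotically hyperbolic or asymptotically flat end of a Cauchy surface, then its mass is at most that of the earlier end. No decay of the metric or the matter is assumed between the two ends, and null infinity need not exist there. Under one more causal condition, the energy lost is at least the flux of gravitational and matter radiation through large ingoing light cones.

## 1. Introduction

An isolated gravitating system loses energy by radiation. Trautman [T], Bondi, van der Burg and Metzner [BBM], and Sachs [Sa] made this precise: the mass of a cut of null infinity decreases at a rate given by the square of the news. Their derivation presupposes an expansion of the metric along a whole interval of null infinity. The comparison with the ADM mass [AM] presupposes further regularity at spatial infinity. Such control is available near Minkowski space [CK], and near spatial infinity for large data [BC]. It is not known for a general solution of the Einstein equation.

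The definition of the mass requires much less, namely one asymptotically hyperbolic slice [CJL]. Chen, Wang and Yau [CWY] obtained the energy-momentum of such a slice as a limit of quasi-local energy. They also computed its initial rate of loss along an evolution that retains the asymptotics. The positive mass theorem [HKLZ] and Penrose inequalities [ABKK, O] are now known on a single slice in great generality. To our knowledge, however, all published comparisons of the masses of two slices, including Chruściel's invariance theorem [Ch], use decay of the spacetime metric between them. In this article we show that mass loss follows from the energy condition and the causal order alone.

Throughout, $(N,\mathbf g)$ is a smooth, oriented, globally hyperbolic four-dimensional spacetime. Its Einstein tensor $T$ satisfies the dominant energy condition: $T(X,Y)\ge0$ for future causal $X,Y$. The data $(g,k)$ of a spacelike hypersurface then satisfy $\mu\ge|\mathfrak J|$, where
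$$\mu=\tfrac12\big(R_g+(\operatorname{tr}k)^2-|k|^2\big),\qquad \mathfrak J=\operatorname{div}k-d\operatorname{tr}k .$$
An *end* is a spacelike hypersurface $[r_0,\infty)\times S^2$ with coordinate spheres $\Sigma_r$. We write $\tilde\sigma$ for the round metric and $\tilde X^i$ for the coordinate functions on $S^2$. All expansions may be differentiated.

**Definition 1.1.** An end is *asymptotically flat* if $g-\delta=O(r^{-\tau})$ and $k=O(r^{-1-\tau})$ for some $\tau>1/2$, and $\mu,\mathfrak J$ are integrable. Its energy-momentum $(E,P)$ is the ADM vector.

An end is *asymptotically hyperbolic* [CWY] if $k=g+p$ and
$$g_{rr}=\frac1{r^2}-\frac1{r^4}+\frac{g^{(-5)}_{rr}}{r^5}+O(r^{-6}),\qquad g_{ab}=r^2\tilde\sigma_{ab}+g^{(0)}_{ab}+\frac{g^{(-1)}_{ab}}r+O(r^{-2}),$$
$$g_{ra},\,p_{ra}=O(r^{-3}),\qquad p_{rr}=O(r^{-4}),\qquad p_{ab}=p^{(0)}_{ab}+\frac{p^{(-1)}_{ab}}r+O(r^{-2}),$$
with $g^{(0)},p^{(0)}$ traceless. Its energy-momentum is
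$$(E,P^i)=\frac1{8\pi}\int_{S^2}(1,\tilde X^i)\,\mathfrak m\,dS^2,\qquad \mathfrak m=\tfrac32\operatorname{tr}g^{(-1)}+\operatorname{tr}p^{(-1)}+g_{rr}^{(-5)}.$$
In both cases the *mass* is $m=\sqrt{E^2-|P|^2}$, provided $E\ge|P|$.

For complete data, $E\ge|P|$ is the positive mass theorem.

**Definition 1.2.** Let $\mathcal E$ be an end that is a closed subset of a smooth spacelike Cauchy surface $M$, and put $F_R=\{r\ge R\}\subset\mathcal E$. An acausal end $\mathcal E'\subset I^+(M)$ is *later than* $\mathcal E$ if

1. $\mathcal E'\setminus I^+(F_R)$ is compact for every $R$, and
2. the coordinate spheres of $\mathcal E$ and $\mathcal E'$ are homologous mod 2 in $N$.

The first condition says that distant points of $\mathcal E'$ receive signals from distant points of $\mathcal E$. It excludes an end lying in a baby universe behind a horizon. The second holds when both families of spheres bound compact regions, or surround the same black holes. To compare two hyperboloids, one takes for $N$ the domain of dependence of the earlier one.

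In Section 6, we prove

**Theorem A** (Theorem 6.1). *Let $\mathcal E$ be asymptotically flat or asymptotically hyperbolic, with mass $m$. Let $\mathcal E'$ be asymptotically hyperbolic, with mass $m'$, and later than $\mathcal E$. Then*
$$m'\le m .$$

Thus the Bondi mass is nonincreasing and bounded by the ADM mass, for data of any size and matter of any kind. The same proof applies to slices through Bondi–Sachs cuts with nonzero shear (Lemma 2.2).

To measure the radiation, let $\gamma_y(s)$, $y\in S^2$, be the future ingoing null geodesics normal to $\Sigma_R\subset\mathcal E$. Normalize their affine tangent $\underline L$ so that the initial expansion is $-|H|$, where $H$ is the mean curvature vector of $\Sigma_R$. Let $s_*(y)$ be the parameter at which $\gamma_y$ ends or enters $I^+(F_R)\cup J^+(\mathcal E')$.

The differential of $y\mapsto\gamma_y(s)$ is a map $\mathcal A:T_yS^2\to\underline L^\perp/\underline L$ between oriented Euclidean planes. Put $\varrho=\sqrt{\det\mathcal A}$ and $\lambda=-\partial_s\varrho$, and let $\mathcal N$ be the anticonformal part of $\nabla_s\mathcal A$. Define
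$$\mathcal F_R=\frac1{16\pi}\int_{S^2}\int_0^{s_*(y)}\frac{|\mathcal N|^2+\varrho^2\,T(\underline L,\underline L)}{\lambda^2}\,ds\,dS^2 .$$
Finally, let $r'(R)$ be the smallest radius of a point of $\mathcal E'\cap J^+(F_R)$. In Section 7, we prove

**Theorem B** (Theorem 7.1). *In the situation of Theorem A, suppose that $m'>0$ and $r'(R)^2/R\to\infty$. Then the energy $E$ of $\mathcal E$ satisfies*
$$E-m'\ \ge\ \limsup_{R\to\infty}\mathcal F_R .$$

**Remark 1.3.** If Bondi–Sachs coordinates do exist between two cuts, then $r'(R)\sim R$, $\lambda\to1$, $ds\to du/2$, and $\mathcal N$ tends to the news tensor. The inequality is then Bondi's formula, with equality in the rest frame of the later cut. In general we obtain only an inequality. We do not know whether the growth condition on $r'(R)$ can be removed from Theorem B.

For Theorem A, we replace the inside of a large sphere of $\mathcal E'$ by weakly gravitating matter of total mass $m'$. We join this sphere to $\mathcal E$ by a slice close to an ingoing light cone. Focusing shows that the matter cannot be hidden behind a surface of small area. On the other hand, Theorem 5.1 shows that all matter outside a set of area $O(m^2)$ contributes almost fully to the ADM mass.

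Several ingredients come from earlier work. Theorem 5.1 refines the use of Jang's equation and harmonic coordinates by Allen, Bryden, Kazaras and Khuri [ABKK], which builds on Dong and Song [DS]. Comparing areas along null congruences is familiar from Wall [Wa]. The gluing follows ideas of Mao, Oh and Tao [MOT] and Miao [Mi]. Theorem B uses the spinor propagation of Ludvigsen and Vickers [LV] (see also Bergqvist [Be]) and the boundary problem of Dougan and Mason [DM].

## 2. Limits of quasi-local data

Let $\Sigma$ be a spacelike sphere whose mean curvature vector $H$ is spacelike and points inward. As in [CWY], its *data* are $(\sigma,|H|,\alpha_H)$. Suppose $\Sigma$ has outward normal $\nu$ and mean curvature $h$ in a slice $(g,k)$. Then
$$|H|^2=h^2-(\operatorname{tr}_\Sigma k)^2,\qquad \alpha_H=-k(\nu,\cdot)+d\operatorname{artanh}(\operatorname{tr}_\Sigma k/h).\tag{2.1}$$
The slice is in *mean curvature gauge* along $\Sigma$ if $\operatorname{tr}_\Sigma k=0$. For the leaves $\Sigma_r$ of an end, write
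$$\sigma=r^2(\tilde\sigma+\vartheta),\qquad |H|=(2+\eta)/r .$$

**Definition 2.1.** The foliation is *round* if $H$ is spacelike and inward, the $C^5(S^2)$ norms of $\vartheta,\eta,\alpha_H$ are $o(r^{-1/2})$, and the following limits exist:
$$E=-\lim\frac r{8\pi}\int_{S^2}\big(\eta+\tfrac12\operatorname{tr}\vartheta\big),\qquad P^i=\lim\frac r{8\pi}\int_{S^2}\alpha_H(\tilde\nabla\tilde X^i),$$
$$C^i=-\lim\frac r{8\pi}\int_{S^2}\tilde X^i\eta,\qquad J^i=\lim\frac r{8\pi}\int_{S^2}\alpha_H(\partial_i\times\tilde X).$$
It is *at rest* if $P=C=J=0$. It is *hyperboloidal* if
$$g\ge\tfrac12r^2\tilde\sigma,\qquad r^2g(\partial_r,\partial_r)\to1,\qquad |k-g|_g\to0 .$$

Here $C$ and $J$ are the center of mass and angular momentum integrals divided by $r$.

These expressions arise from the constraints linearized at Euclidean data, which we denote by $\dot\mu,\dot{\mathfrak J}$. Let $V$ be affine and $Y$ a Euclidean Killing field. On a ball or a spherical shell,
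$$\int\big(V\dot\mu-\dot{\mathfrak J}(Y)\big)=\mathcal Q_{\rm out}-\mathcal Q_{\rm in}.\tag{2.2}$$
On the unit sphere the boundary term is
$$\mathcal Q=\int_{S^2}\Big[-V\dot\eta+\tfrac12(\partial_rV-V)\operatorname{tr}\dot\vartheta+\dot\alpha_H(Y^\top)\Big],$$
and on other spheres it is given by scaling. This follows by integration by parts from
$$2\dot\eta=(d\operatorname{tr}\dot g-\operatorname{div}\dot g)(\nu)-\operatorname{div}_{S^2}\dot g(\nu,\cdot)-\operatorname{tr}\dot\vartheta,\qquad \dot\alpha_H=-\dot k(\nu,\cdot)+\tfrac12d\operatorname{tr}_{S^2}\dot k .$$

**Lemma 2.2.**

1. *The coordinate foliation of an asymptotically flat end is round, with $C=J=0$, and $(E,P)$ is the ADM vector.*
2. *For each boost $\Lambda$, an asymptotically hyperbolic end has a round hyperboloidal foliation with energy-momentum $\Lambda(E,P)$, with $C$ equal to the linear momentum, and with $J=0$.*
3. *In Bondi–Sachs coordinates near a cut $u=u_0$, the hypersurface $u=u_0+1/(2r)$ is round and hyperboloidal. It carries the Bondi energy-momentum, and $C=P$, $J=0$.*

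*Proof.* (1) The integrals in Definition 2.1 differ from their linearizations by $O(r^{1-2\tau})$. For $E$ and $P$, the linearizations are the ADM integrals. For $C$ and $J$, by (2.2), they are bounded by a multiple of
$$r^{-1}\Big(1+\int_{|x|<r}|x|\,(|\dot\mu|+|\dot{\mathfrak J}|)\Big).$$
This tends to zero because $\dot\mu$ and $\dot{\mathfrak J}$ are integrable.

(2) Let $\Lambda$ have first row $(a^0,a^i)$ and put $\tilde F=(a^0+\sum a^i\tilde X^i)^{-1}$. By [CWY, Lemma 4.1], the spheres $r=R\tilde F$ satisfy
$$\sigma=R^2\tilde F^2\tilde\sigma+O(1),\qquad |H|=\frac2R-\frac{\mathfrak m}{\tilde F^3R^2}+O(R^{-3}).$$
The proof of that lemma also gives $h+\operatorname{tr}_\Sigma k=4+O(R^{-2})$. On tangent vectors, $k(\nu,\cdot)=p(\nu,\cdot)=O(R^{-2})$. So (2.1) yields
$$\alpha_H=(2R)^{-1}d(\tilde F^{-3}\mathfrak m)+O(R^{-2}).$$
The metric $\tilde F^2\tilde\sigma$ is round, and its coordinate functions $\hat X$ satisfy $(1,\hat X)=\tilde F\Lambda(1,\tilde X)$. Substitution in Definition 2.1 gives the four limits. The hyperboloidal conditions are immediate from Definition 1.1.

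(3) The metric is
$$-UV\,du^2-2U\,du\,dr+r^2h_{ab}(dx^a+W^adu)(dx^b+W^bdu),$$
with coefficients smooth in $1/r$ and $\det h=\det\tilde\sigma$. They satisfy
$$U=1+O(r^{-2}),\qquad V=1-\frac{2m_B}r+O(r^{-2}),\qquad W=\frac w{r^2}+O(r^{-3}),$$
where $h=\tilde\sigma+\mathsf C/r+O(r^{-2})$ and $w=\frac12\operatorname{div}\mathsf C$. Computing with the null normals $\partial_r$ and $\partial_u-W-\frac V2\partial_r$ gives, up to $O(r^{-2})$,
$$\operatorname{tr}\vartheta=0,\qquad \eta=-\frac{2m_B-\operatorname{div}w}r,\qquad \alpha_H=\frac{dm_B-\frac12d\operatorname{div}w-w}r .$$
Since $\mathsf C$ is traceless, $w$ is orthogonal to all conformal Killing fields. Hence only $m_B$ contributes to the limits.

Finally, $r^{-2}\mathbf g$ extends smoothly to $\Omega=1/r=0$, where it induces $d\Omega^2+\tilde\sigma$ on the hypersurface. The conformal transformation law for $k$ then gives $|k-g|_g=O(r^{-1})$. ∎

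In cases (2) and (3), a future timelike energy-momentum can therefore be brought to rest, and then $E$ is the mass.

## 3. Filling in and gluing initial data

From now on, $c$ denotes a positive constant that may change from line to line.

**Lemma 3.1.** *Let $A$ be the unit ball or the shell $1\le|x|\le2$. On each boundary sphere, prescribe smooth data within $\varepsilon\ll1$ of the Euclidean data in $C^5$. Let $\mu_*$ and $\mathfrak J_*$ be the affine function and the Killing field that satisfy (2.2), with $\mathcal Q$ evaluated on the deviations from the Euclidean data.*

*Then there are smooth $(g,k)$ on $A$ that induce the prescribed data in mean curvature gauge and satisfy*
$$\|g-\delta\|_{C^2}+\|k\|_{C^1}\le c\varepsilon,\qquad |\mu-\mu_*|+|\mathfrak J-\mathfrak J_*|\le c\varepsilon^2 .$$

*Proof.* Near the unit sphere, put $t=|x|-1$ and
$$g^0=dt^2+(1+t|H|)\sigma+t^2(1+\beta_1)\tilde\sigma,\qquad k^0=-2\,dt\odot\alpha_H+t(\beta_2\tilde\sigma+2\,dt\odot\beta_3).$$
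Treat a second boundary sphere likewise, and interpolate to Euclidean data with fixed cutoffs. These tensors induce the prescribed data for any functions $\beta_1,\beta_2$ and any one-form $\beta_3$.

After changing $(\mu_*,\mathfrak J_*)$ by $O(\varepsilon^2)$, we may assume that
$$f=\mu_*-\dot\mu(g^0-\delta)\qquad\text{and}\qquad Z=\mathfrak J_*-\dot{\mathfrak J}(k^0)$$
are orthogonal to affine functions and to Killing fields, respectively. By (2.2), this condition does not involve the $\beta_i$. On the boundary, the $\beta_i$ contribute $-2\beta_1$ to $\dot\mu$ and $-2\beta_2\,dt+\beta_3$ to $\dot{\mathfrak J}$. Choose them so that $f$ and $Z$ vanish there. Then $f,Z\in W^{1,4}_0$, with norm $O(\varepsilon)$.

Bogovskii's theorem [Ga, Section III.3] says that the divergence $W_0^{j+1,4}\to W_0^{j,4}$ has a bounded right inverse on functions of mean zero. Applying it twice and symmetrizing, we write $2f=\partial_i\partial_jb^{ij}$ with $b\in W_0^{3,4}$ symmetric.

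Next write $Z^i=\partial_jw^{ij}$. The antisymmetric part of $w$ has mean zero, so it equals $\partial_la^{ijl}$ with $a$ antisymmetric in $i,j$. The symmetric tensor
$$\pi^{ij}=w^{(ij)}+\partial_l(a^{ilj}+a^{jli})\in W_0^{2,4}$$
then has divergence $Z$.

Add $b-\frac12(\operatorname{tr}b)\delta$ to $g^0$, and $\pi-\frac12(\operatorname{tr}\pi)\delta$ to $k^0$. The linearized constraints become $(\mu_*,\mathfrak J_*)$. Since $W^{3,4}\subset C^2$, the nonlinear error is $O(\varepsilon^2)$ pointwise. Finally, approximate $b$ and $\pi$ by smooth compactly supported tensors. ∎

In particular, consider a round foliation at rest with energy $m'>0$. After rescaling, a large leaf $\Sigma_{r_1}$ bounds a nearly Euclidean ball $B$ on which
$$r_1^3(\mu,\mathfrak J)\to(6m',0)\quad\text{uniformly as }r_1\to\infty.\tag{3.1}$$

**Lemma 3.2.** *Let $\Sigma$ be a boundary sphere of a spacelike hypersurface, with $h>|\operatorname{tr}_\Sigma k|$ for one choice of normal. The hypersurface can be changed in an arbitrarily thin collar so that it is in mean curvature gauge along $\Sigma$.*

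*Proof.* Use normal exponential coordinates $(z,b,x)$ about $\Sigma$, with $b$ timelike and the hypersurface given by $b=O(z^2)$, $z\ge0$. The required tangent plane is $b=\beta(x)z$, with $|\beta|<1$.

Take $\zeta$ supported in $[0,3)$ with $\zeta(0)=0$, $\zeta'(0)=1$ and $|\zeta'|\le1$. Add $\kappa\beta(x)\zeta(z/\kappa)$ to the graph. On $0\le z\le3\kappa$, the new metric is
$$(1-\beta^2\zeta'^2)\,dz^2+\sigma+O(\kappa).\tag{3.2}$$
It is positive definite for small $\kappa$. ∎

Under $(g,k)\mapsto(v^4g,v^2k)$, the new densities satisfy
$$v^4(\tilde\mu-|\tilde{\mathfrak J}|)\ge\mu-|\mathfrak J|+4v^{-1}(-\Delta v-|k||\nabla v|).\tag{3.3}$$

**Lemma 3.3.** *Let $(g,k)$ satisfy $\mu\ge|\mathfrak J|$. Suppose that there is a positive function $z$ without critical points such that*
$$\big|\Delta z-2z^{-1}|\nabla z|^2\big|+|k||\nabla z|\le cz^{-2}|\nabla z|^2 .$$
*Then, for $\Lambda$ large and every $\kappa>0$, the factor $v=1+\kappa(1-e^{-\Lambda/z})$ gives $\tilde\mu>|\tilde{\mathfrak J}|$.*

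*Proof.* We have
$$-\Delta v-|k||\nabla v|\ge\kappa\Lambda z^{-4}e^{-\Lambda/z}(\Lambda-c)|\nabla z|^2 .$$
Now apply (3.3). ∎

Such a function $z$ exists on every compact connected manifold with nonempty boundary. The deformation preserves the mean curvature gauge.

**Lemma 3.4.** *Let two initial data sets with $\mu>|\mathfrak J|$ lie on opposite sides of a common boundary sphere. Suppose that they induce the same data on it, in mean curvature gauge. Then their union can be smoothed near the sphere, keeping $\mu>|\mathfrak J|$. The change can be made arbitrarily small in $C^0$ for the metric, and in $C^2$ for $(g,k)$ away from the sphere.*

*Proof.* Use Gaussian coordinates $g^\pm=dt^2+\gamma^\pm$, and extend both sides smoothly across $t=0$. Interpolate $\gamma^\pm$ and $k^\pm$ with a cutoff $\chi(t/\kappa)$ on $|t|\le\kappa$.

The only possibly unbounded terms in $\mu$ and $\mathfrak J$ are $\operatorname{tr}_\gamma\partial_t^2\gamma$, $\operatorname{tr}_\gamma\partial_tk$, and the tangential components of $\partial_tk(\partial_t,\cdot)$. We have $\gamma^+-\gamma^-=tB+O(t^2)$ with $B$ traceless. Also $\operatorname{tr}_\gamma k$ and the tangential part of $k(\partial_t,\cdot)$ do not jump. Hence these terms are bounded independently of $\kappa$.

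Choose a convex function $\omega(t)$ with $\omega''\ge1$ on $|t|\le\kappa$, with $\omega''=0$ for $|t|\ge2\kappa$, and with $|\omega|+|\omega'|\le c\kappa$. Apply (3.3) with $v=1-\Lambda\chi_0\omega$, where $\chi_0$ is a fixed cutoff equal to one near $t=0$.

A large fixed $\Lambda$ makes $\mu-|\mathfrak J|$ positive on $|t|\le\kappa$. Elsewhere the loss is $O(\Lambda\kappa)$, which the strict inequality absorbs. ∎

## 4. Ingoing light cones

In this section $\mathcal E$ is round, and $\mathcal E'$ is round, hyperboloidal and later than $\mathcal E$. We use two theorems of Bernal and Sánchez [BS, Theorems 1.1 and 1.2]:

- A compact acausal spacelike hypersurface with boundary extends to a smooth spacelike Cauchy surface.
- There is a splitting $N=\mathbb R\times M$ with $\mathbf g=-\beta\,dt^2+g_t$ and $M=\{t=0\}$.

Let $\Pi:N\to M$ be the projection.

Fix a large leaf $\Sigma'=\Sigma'_{r_1}$ of $\mathcal E'$. Take $R$ so large that $J^+(F)$ misses $\Sigma'$, where $F=F_R$. The set $J^+(F)$ is closed. Every point of the *front* $\mathcal H=\partial J^+(F)\cap I^+(M)$ lies on one of the generators $\gamma_y$.

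Let $s_c(y)>0$ be the parameter at which $\gamma_y$ ends or enters $I^+(F)$. Before $s_c(y)$, it has no focal point and meets no other generator. Raychaudhuri's equation gives $\varrho''\le0$, and $\varrho'(0)<0$. Thus area decreases along the generators.

**Lemma 4.1.** *If $\gamma_{y_0}(s_0)\in\mathcal H$ is not a focal point and lies on no other generator, then $\gamma_y(s)\in\mathcal H$ for all $(y,s)$ near $(y_0,s_0)$.*

*Proof.* Let $(y_j,s_j)\to(y_0,s_0)$. The front is locally a continuous graph over $M$. So there are points $\gamma_{y_j'}(s_j')\in\mathcal H$ converging to $\gamma_{y_0}(s_0)$ with the same projections as $\gamma_{y_j}(s_j)$.

By global hyperbolicity, their generators subconverge to a generator ending at $\gamma_{y_0}(s_0)$. Hence $(y'_j,s_j')\to(y_0,s_0)$. The map $(y,s)\mapsto\Pi\gamma_y(s)$ is a local diffeomorphism there, so $(y_j',s_j')=(y_j,s_j)$ for large $j$. ∎

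It follows that $s_c$ is lower semicontinuous. So is $s_*$, since on $\mathcal H$ the set $J^+(\mathcal E')$ agrees with the closed set $J^+(\mathcal E'\setminus I^+(F))$.

For $x\in S^2$, follow the curve $r\mapsto(r,x)$ in $\mathcal E'$ from $\Sigma'$ to its first point $q(x)$ in $J^+(F)$. This point exists by Definition 1.2(1). We call the segment the *ray* over $x$.

**Lemma 4.2.** *There is an open set $X_0\subset S^2$ of full measure with the following properties. For $x\in X_0$, the ray meets $\mathcal H$ transversally at $q(x)=\gamma_{y(x)}(s_*(y(x)))$, and $s_*(y(x))<s_c(y(x))$. The map $x\mapsto y(x)$ is a diffeomorphism onto an open set, on which $s_*$ is smooth.*

*Proof.* Each $\gamma_y$ meets $\mathcal E'$ at most once, and does so transversally. The angular coordinate of the intersection is a smooth function on an open set of $y$. By Sard's theorem, almost every $x$ is a regular value of this function. For such $x$, the point $q(x)$ is not focal. Near it, each generator through it determines a local sheet $r=\phi(x)$ in $\mathcal E'$.

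Countably many local sheets suffice, and two sheets are tangent at almost every point where they meet. At a tangency, two distinct generators would be the two opposite null normals of one plane. Both sides of that plane would then lie in $I^+(F)$, including the part of the ray just before $q(x)$. This is impossible.

So for almost every $x$ the generator is unique, and Lemma 4.1 applies. By acausality of $\mathcal E'$, the generator does not enter $J^+(\mathcal E')$ before $q(x)$. The remaining assertions follow from the inverse function theorem. ∎

For a smooth function $\tau$ with $0<\tau<s_c$, write $S_\tau=\{\gamma_y(\tau(y))\}$.

**Proposition 4.3.** *Let $X\subset X_0$ be compact, and let $\tau_1$ be smooth with $0<\tau_1<s_*$. Then there is a smooth $\tau$ with $\tau_1\le\tau\le s_*$ and $\tau<s_c$, and a compact connected spacelike hypersurface $Z$, such that:*

- *$Z$ has inner boundary $\Sigma'$ and outer boundary $S_\tau$;*
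- *$Z$ agrees with $\mathcal E'$ near $\Sigma'$ and near the rays over $X$.*

*Proof.* Put $\tau=\chi s_*+(1-\chi)\tau_1$, where the cutoff $\chi$ is supported in $y(X_0)$ and equals one near $y(X)$. Let $K$ be the union of $S_\tau$, $\Sigma'$ and the rays over $X$. We check that $K$ is acausal.

- The surface $S_\tau$ is acausal, because it meets each generator once, before $s_c$.
- A point of $K$ in $J^+(S_\tau)$ lies in $J^+(F)$, and hence in $S_\tau$.
- A point of $S_\tau$ in $J^+(\mathcal E')$ lies in the acausal set $\mathcal E'$.

Choose a spacelike ribbon through $S_\tau$ that agrees with $\mathcal E'$ near $q(X)$. Together with $\mathcal E'$, it forms a spacelike hypersurface near $K$. The causal relation is closed and $N$ is strongly causal, so a small compact neighborhood of $K$ in this hypersurface is acausal. Extend it to a Cauchy surface.

The sphere $S_\tau$ projects to a sphere isotopic to $\Sigma_R$. So it separates the Cauchy surface, and its outer side is noncompact. The rays join its inner side to the outer side of $\Sigma'$. By Definition 1.2(2), the two spheres bound a compact region. This region is $Z$. ∎

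The next proposition says that $\Sigma'$ cannot be enclosed with little area. For a positive semidefinite form $\gamma$ on a three-manifold, define the density
$$|du|_\gamma=\big(\operatorname{cof}(\gamma)^{ij}u_iu_j\big)^{1/2}dx .$$
It equals $|\nabla u|\,dV$ when $\gamma$ is definite. If $u=x^3$, it is $\sqrt{\gamma_{11}\gamma_{22}-\gamma_{12}^2}\,dx$. It is therefore monotone, homogeneous of degree one, and concave in $\gamma$.

**Proposition 4.4.** *For every $\delta>0$, there is a compact connected spacelike hypersurface $Z'$ with inner boundary $\Sigma'$ and outer boundary $\Sigma_R$, in mean curvature gauge along both, such that*
$$\int_{\Sigma'}u\le c\Big(\int_{Z'}|du|+\int_{\Sigma_R}u+\delta r_1^2\Big)\tag{4.1}$$
*for every Lipschitz $u:Z'\to[0,1]$. The constant $c$ is absolute.*

*Proof.* Take $X$ with $|S^2\setminus X|\le\delta$. Attach to $Z$ the null collar $\{0\le s\le\tau\}$. The result is the graph of a continuous, piecewise smooth function $f_0$ over a compact region of $M$. Its induced metric
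$$g[f_0]=g_{f_0}-\beta\,df_0^2$$
is positive semidefinite.

We first prove (4.1) for this metric. On the rays, $g\ge\frac12r_1^2\tilde\sigma$. Integrating along them gives
$$r_1^2\int_Xu(r_1,x)\,dS^2\le2\int_Z|du|+2\int_{q(X)}u\,dA .$$
On the collar, $|du|=|\partial_su|\,\varrho^2\,ds\,dS^2$. Since $\varrho$ decreases,
$$\int_{S_\tau}u\,dA\le\int_{\Sigma_R}u\,dA+\int_{\rm collar}|du| .$$
These two estimates prove (4.1) for $g[f_0]$. We now make three changes, each costing only an absolute factor in $c$.

*Making the graph spacelike.* Near the graph, suppose that $|\partial_t\log\beta|\le\Lambda/4$ and $-\frac\Lambda4g_t\le\partial_tg_t\le\frac\Lambda4g_t$. Put
$$f_1=f_0-\kappa\Lambda^{-1}\sinh(\Lambda f_0),\qquad a=\kappa\cosh(\Lambda f_0).$$
Then $df_1=(1-a)\,df_0$ and $|f_1-f_0|\le a/\Lambda$. For small $\kappa$,
$$g[f_1]\ge(1-\tfrac a4)g_{f_0}-(1-a)\beta\,df_0^2=(1-a)g[f_0]+\tfrac34a\,g_{f_0}.$$
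The sphere $\Sigma_R$ does not move, because $f_0=0$ there. We cut off the change near $\Sigma'$, where the graph is already spacelike. Then $g[f_1]$ is uniformly positive and at least $\frac12g[f_0]$.

*Smoothing the corner.* Let $\Phi_z$ be the flow of a vector field transverse to the corner and supported near it. Put $f_2=\int f_1\circ\Phi_z\,d\nu(z)$, where $\nu$ is a smooth probability measure concentrated near $0$. This function is smooth. By Jensen's inequality and uniform positivity,
$$g[f_2]\ge\tfrac12\int\Phi_z^*g[f_1]\,d\nu(z).$$
Each $\Phi_z^*g[f_1]$ satisfies (4.1), because $\Phi_z$ fixes the boundary. By concavity, so does $g[f_2]$.

*Adjusting the gauge.* Apply Lemma 3.2 at both boundary spheres. In each collar, the metric (3.2) dominates $\frac12\sigma$. So the values of $u$ on the two faces of the collar differ in $L^1$ by at most $2\int|du|$. The complement of the collars is almost isometric to the previous hypersurface. Hence (4.1) persists. ∎

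## 5. Energy of matter outside a set of small area

**Theorem 5.1.** *Let $(M,g,k)$ be a complete, connected, oriented initial data set with one end and with $\mu>|\mathfrak J|$. Suppose that near infinity $k=0$, $g=(1+\frac m{2r})^4\delta_{ij}+O(r^{-2})$ and $R_g=O(r^{-4})$.*

*Then, for every small $\delta>0$, there is a compactly supported Lipschitz function $u:M\to[0,1]$ with*
$$\int_M|du|\le c\,\delta^{-4}m^2,\qquad \int_M(1-u)(\mu-|\mathfrak J|)\,dV\le8\pi(1+c\delta)\,m .$$
*The constant $c$ is absolute.*

*Proof.* **Step 1: Jang's equation.** We use the following results of Schoen and Yau [SY], in the form of [Ei, Propositions 7 and 9].

Jang's equation has a solution $f$ on a domain $U$ containing the end. The metric $\bar g=g+df^2$ is complete and asymptotically flat with mass $m$. Its other ends, finite in number, converge in $C^2$ to product cylinders over $\partial U$, along which $|f|\to\infty$. Moreover,
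$$\int_U\big(2|\nabla\phi|^2+R_{\bar g}\phi^2\big)\,d\bar V\ge2\int_U(\mu-|\mathfrak J|)\phi^2\,d\bar V\tag{5.1}$$
for $\phi$ that vanishes far along the cylinders and is bounded with finite energy. The operator $-2\Delta+R_{\partial U}$ is positive on $\partial U$.

Truncate at $U_0=\{|f|\le t_0\}$. The mean curvature $h$ of $\partial U_0$, with respect to its outward normal, tends to zero as $t_0\to\infty$. Put
$$I_a(\phi)=\int_{U_0}\big(a|\nabla\phi|^2+R_{\bar g}\phi^2\big)+2\int_{\partial U_0}h\phi^2 .$$
Suppose $\phi$ is supported in $\{t_0/2\le|f|\le t_0\}$. Positivity on the cross-sections and the trace inequality give $I_3(\phi)\ge c_1\int\phi^2$, with $c_1>0$ independent of large $t_0$.

For general $\phi$, use a partition $\chi_1^2+\chi_2^2=1$ depending on $|f|/t_0$. Take $\chi_1=1$ for $|f|\le t_0/2$ and $\chi_1=0$ near $\partial U_0$. Apply (5.1) to $\chi_1\phi$ and the preceding bound to $\chi_2\phi$. The localization error is $O(t_0^{-2})\phi^2$. It is absorbed, since $\mu-|\mathfrak J|$ has a positive lower bound near $\partial U$. Hence
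$$I_8(\phi)\ge5\int_{U_0}|\nabla\phi|^2+2\int_{|f|\le t_0/2}(\mu-|\mathfrak J|)\phi^2 .\tag{5.2}$$

Minimize $I_8$ among functions tending to one at infinity. The minimizer $w$ is positive and solves
$$-8\Delta w+R_{\bar g}w=0,\qquad 4\partial_\nu w+hw=0 .$$
So $\tilde g=w^4\bar g$ is scalar flat with minimal boundary. Integration by parts shows that its mass $\tilde m$ satisfies
$$16\pi(m-\tilde m)=I_8(w).\tag{5.3}$$

**Step 2: harmonic coordinates.** Let $M_{\rm ext}$ be the exterior region of $(U_0,\tilde g)$ [HI, Lemma 4.1]. It has minimal boundary and is diffeomorphic to $\mathbb R^3$ minus finitely many balls. Let $\mathbf x=(x^1,x^2,x^3)$ be the harmonic functions on it that are asymptotic to the coordinates and have Neumann boundary values. By [BKKS, Theorem 1.2],
$$16\pi\tilde m\ge\int_{M_{\rm ext}}\frac{|\nabla^2x^i|^2}{|\nabla x^i|}\,d\tilde V.\tag{5.4}$$
In particular, $0\le\tilde m<m$. Define
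$$Q^2=(w-1)^2+\sum_{i,j}\big(\tilde g(dx^i,dx^j)-\delta^{ij}\big)^2 .$$
Then $Q\to0$ at infinity. On $\partial M_{\rm ext}$ we have $Q\ge1$, because $d\mathbf x$ is singular there. On $\{Q<\delta\}$, the metrics $\tilde g$ and $\bar g$ are comparable, and $\mathbf x$ is almost a local isometry. By (5.2)–(5.4),
$$\int_{\{Q<\delta\}}|\nabla Q|^2\le cm.\tag{5.5}$$

**Step 3: the area bound.** For a regular value $s\in(0,\delta)$, let $A(s)$ be the area of $\{Q=s\}$. For $z\in\mathbb R^3$, let $n_s(z)$ count the points of $\mathbf x^{-1}(z)\cap\{Q<s\}$.

The function $n_s-1$ is integer valued and compactly supported, and its total variation is at most $cA(s)$. The Sobolev inequality gives
$$\int|n_s-1|\le\int|n_s-1|^{3/2}\le cA(s)^{3/2}.$$
Consequently, for regular values $s<t<\delta$,
$$\operatorname{vol}\{s\le Q<t\}\le c\int(n_t-n_s)\le c\big(A(s)^{3/2}+A(t)^{3/2}\big).\tag{5.6}$$

Set $s_j=\frac\delta4(1+2^{-j})$, $t_j=\frac\delta4(4-2^{-j})$ and $a_j=\int_{s_j}^{t_j}A(s)\,ds$. By the coarea formula, the sequence $a_j$ is bounded. Choose regular values $s\in(s_{j+1},s_j)$ and $t\in(t_j,t_{j+1})$ with $A(s),A(t)\le c2^ja_{j+1}/\delta$. The coarea formula, the Cauchy–Schwarz inequality, (5.5) and (5.6) give
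$$a_j\le c\,m^{1/2}\big(2^ja_{j+1}/\delta\big)^{3/4}.$$
Iteration yields $a_0\le c\,m^2\delta^{-3}$.

Let $u$ be zero where $Q\le\delta/2$, one where $Q\ge3\delta/4$, and linear in $Q$ in between. Extend it by one outside $M_{\rm ext}$. Since $g\le\bar g$, we obtain
$$\int|du|_g\le ca_0/\delta\le c\,\delta^{-4}m^2 .$$

Where $u<1$, we have $w\ge1-\delta$. Also $dV\le d\bar V$. So (5.2) and (5.3) give the second estimate on $\{|f|\le t_0/2\}$. The rest of $U$ has arbitrarily small $g$-volume when $t_0$ is large, so we may assume that it contributes at most $\delta m$. ∎

## 6. Monotonicity of the mass

**Theorem 6.1.** *There is an absolute constant $c_0$ with the following property. Let $\mathcal E$ be round with charges $(E,P,C,J)$. Let $\mathcal E'$ be later than $\mathcal E$, round, hyperboloidal and at rest, with energy $m'>0$. Then*
$$E+c_0(|C|+|J|)\ge\sqrt{m'^2+|P|^2}.$$

*Proof.* Take any $\epsilon>c_0(|C|+|J|)$ with $E+\epsilon>|P|$, and put
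$$m_*=\sqrt{(E+\epsilon)^2-|P|^2}.$$
It suffices to prove $m'\le m_*$. Indeed, if the asserted inequality failed, some such $\epsilon$ would give $m_*<m'$.

Fix $\delta>0$, then $r_1$ large, then $R$ large. We assemble a complete initial data set from four pieces.

*The middle piece* is the hypersurface $Z'$ of Proposition 4.4.

*The exterior* lies in the Schwarzschild spacetime of mass $m_*$, written in isotropic coordinates $(t,x)$. Choose $v$ with $|v|<1$ so that the slice $t=v\cdot x$ has energy-momentum $(E+\epsilon,P)$. Keep the part of this slice outside its asymptotically flat coordinate sphere of radius $2R$.

Far outside that sphere, bend the slice to $t=0$ by means of
$$t=\chi(L^{-1}\log|x|)\,v\cdot x ,$$
where $\chi$ is a cutoff and $L$ is large. The slice remains spacelike. Put it in mean curvature gauge along its boundary by Lemma 3.2. Its metric dominates a multiple of the Euclidean metric that depends only on $v$.

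Apply Lemma 3.3 to both pieces, with $z=|x|$ on the exterior. The deformation can be taken so small that all estimates persist and the mass of the exterior is at most $m_*+\delta$.

*The ball* $B$ fills in the inner boundary of $Z'$ by Lemma 3.1. It satisfies (3.1).

*The shell* joins the outer boundary of $Z'$ to the exterior, again by Lemma 3.1. By Lemma 2.2(1), its densities multiplied by $R^3$ converge as $R\to\infty$ to an affine function and a Killing field. Their moments are $(\epsilon,0,-C,-J)$. The affine function is a fixed positive multiple of $\epsilon$ plus $O(|C|)$, and the Killing field is $O(|J|)$. So $\mu>|\mathfrak J|$ on the shell if $c_0$ is large enough.

Smooth the three junctions by Lemma 3.4. The result satisfies the hypotheses of Theorem 5.1. Let $u$ be the function that theorem provides. Constants may now depend on $m'$, $m_*$ and $v$, but not on $\delta$, $r_1$ or $R$.

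Since $u$ has compact support, integration along radial lines in the shell and the exterior gives $\int_{\Sigma_R}u\le c\int|du|$. Then (4.1) gives
$$\int_{\Sigma'}u\le c\,(\delta^{-4}+\delta r_1^2).$$
On the nearly Euclidean ball $B$, the divergence theorem gives
$$\int_Bu\le c\,r_1\Big(\int_{\Sigma'}u+\int_B|du|\Big)\le c\,(\delta^{-4}r_1+\delta r_1^3).$$
Combining this with (3.1) and Theorem 5.1, we obtain
$$8\pi m'\le8\pi(1+c\delta)(m_*+\delta)+c\,\delta^{-4}r_1^{-2}+c\delta+o(1),$$
where $o(1)\to0$ as $r_1\to\infty$. Let $r_1\to\infty$ and then $\delta\to0$. ∎

*Proof of Theorem A.* We may assume $m'>0$. By Lemma 2.2, we may foliate $\mathcal E'$ at rest. Definition 1.2 is unaffected by such a change of foliation.

If $\mathcal E$ is asymptotically flat, then $C=J=0$, and Theorem 6.1 gives $m'\le m$. If $\mathcal E$ is asymptotically hyperbolic with $m>0$, foliate it at rest as well.

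If $\mathcal E$ is asymptotically hyperbolic with $m=0$, there are foliations for which $E=|P|=|C|$ is arbitrarily small and $J=0$. Theorem 6.1 then contradicts $m'>0$. ∎

## 7. Energy loss formula

We use two-component spinors and the spin coefficients of [PR], and write $X\cdot Y=-\mathbf g(X,Y)$.

On a spacelike sphere $S$, choose a spin frame $(o,\iota)$ whose flagpoles are the null normals, with $l=o\bar o$ *ingoing*. Let $\rho$ and $\varsigma$ be the convergence and shear of $l$, and let $\rho'$ be the convergence of $\iota\bar\iota$. For a spinor $\psi$ with components $\psi_0,\psi_1$, the Nester–Witten integral is
$$\mathcal W_S(\psi)=\int_S\Big[\rho'|\psi_0|^2-\rho|\psi_1|^2-2\operatorname{Re}(\bar\psi_1\,\eth'\psi_0)\Big]dA.\tag{7.1}$$
Put $\xi=\psi\bar\psi$. We need two standard forms of Witten's identity [Wi, LV, DM].

First, let $Z$ be a compact spacelike hypersurface with future normal $n$ and outer boundary $S$. With $|\psi|^2=\xi\cdot n$,
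$$\mathcal W_S(\psi)=\int_Z\Big(|\hat\nabla\psi|^2-|\hat D\psi|^2+\tfrac12T(\xi,n)\Big)dV.\tag{7.2}$$
Here $\hat\nabla$ is the spacetime connection along $Z$ and $\hat D$ is Witten's operator. Both are determined by $(g,k)$.

Second, consider the null collar between $\Sigma_R$ and $S_\tau$, with $l=\underline L$ and $o$ parallel. Suppose that $\partial_s\psi_0=0$ and $\eth'\psi_0+\rho\psi_1=0$. Then
$$\mathcal W_{\Sigma_R}(\psi)-\mathcal W_{S_\tau}(\psi)=\int\Big(|\eth\psi_0+\varsigma\psi_1|^2+\tfrac12T(\xi,l)\Big)ds\,dA.\tag{7.3}$$
These two conditions do not depend on the choice of cross-sections.

We apply the identities to pairs $\psi=(\psi^1,\psi^2)$, summing $\mathcal W$, $\xi$ and squared norms over the pair. The components $\psi_0,\psi_1$ then take values in $\mathbb C^2$, and
$$|\xi|:=\sqrt{\xi\cdot\xi}=\sqrt2\,|\psi_0\wedge\psi_1|\le|\psi|^2 .$$

**Theorem 7.1.** *Let $\mathcal E$ be round with energy $E$. Let $\mathcal E'$ be later than $\mathcal E$, round, hyperboloidal and at rest, with energy $m'>0$. Along any sequence $R\to\infty$ with $r'(R)^2/R\to\infty$,*
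$$\limsup\mathcal F_R\le E-m' .$$

*Proof.* Fix $r_1$ large and take $R$ large in the sequence. Apply Proposition 4.3 with $|X|\ge2\pi$ and any $\tau_1$. Constants may depend on $E$ and $m'$, but not on $r_1$, $R$ or $\tau_1$.

**Step 1: spinors on the light cone.** In Minkowski space, take a constant pair with $\xi=\partial_t$. On the sphere of radius $R$, its component $\psi_0$ satisfies
$$|\psi_0|=1,\qquad \eth\psi_0=0,\qquad \langle\eth'\psi_0,\psi_0\rangle=0,\qquad |\eth'\psi_0|^2=\frac1{2R^2}.$$
The map $[\psi_0]:S^2\to\mathbb{CP}^1$ is a homothety.

Transplant $\psi_0$ to $\Sigma_R$, using the symmetric isometry between $R^2\tilde\sigma$ and $\sigma$. Extend it to the collar by $\partial_s\psi_0=0$, and set $\psi_1^*=-\eth'\psi_0/\rho$. Call the resulting pair $\psi^*$. Define
$$a=\sqrt2\,\varrho^2\,\psi_0\wedge\eth'\psi_0,\qquad b=\sqrt2\,\varrho^2\,\psi_0\wedge\eth\psi_0 .$$
The wedge products are the components of the differential of $[\psi_0]$, that is, of $\mathcal A^{-1}$. So, up to conjugation and constant phases, $a$ and $b$ are the conformal and anticonformal parts of $\mathcal A$ in a parallel frame. Let a dot denote $\partial_s$ and put $\Phi=\frac12T(l,l)$. We have
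$$|a|^2-|b|^2=\varrho^2,\qquad \dot b=\varsigma a-\rho b,\qquad |\dot b|^2=\tfrac12|\mathcal N|^2,$$
$$\rho=\lambda/\varrho,\qquad \dot\rho=\rho^2+|\varsigma|^2+\Phi .$$
In particular,
$$|\xi^*|=\frac{|a|}{\varrho\lambda}\ge\frac1\lambda.\tag{7.4}$$

On $\Sigma_R$ we have $\rho=|H|/2$, $\rho'=-|H|/4$, $b=o(R^{1/2})$ and $\langle\eth'\psi_0,\psi_0\rangle=o(R^{-3/2})$. Therefore $|\eth'\psi_0|^2\varrho^2=\frac12+o(R^{-1})$, and
$$\mathcal W_{\Sigma_R}(\psi^*)=\int_{S^2}\Big(\frac1{|H|}-\frac{|H|\varrho^2}4\Big)dS^2+o(1)=4\pi E+o(1).$$

We next bound the integrand in (7.3) from below. Wedging with the unit vector $\psi_0$ gives
$$|\eth\psi_0+\varsigma\psi_1^*|^2\ge\frac{|\dot b|^2}{2\varrho^2\lambda^2}.$$
The vector $\xi^*-\frac12|\xi^*|^2l$ is future null, so $T(\xi^*,l)\ge|\xi^*|^2\Phi$. Thus the right side of (7.3) is at least $\frac12\int_{S^2}\mathbf e\,dS^2$, where
$$\mathbf e(y)=\int_0^{\tau(y)}e\,ds,\qquad e=\frac{|\dot b|^2+\Phi|a|^2}{\lambda^2}\ge\frac{|\mathcal N|^2+\varrho^2T(l,l)}{2\lambda^2}.$$

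**Step 2: Witten's equation inside.** Put $Z$ in mean curvature gauge along $\Sigma'$ by Lemma 3.2, and attach the ball $B$ of (3.1). The resulting metric is Lipschitz. The boundary term (7.1) depends only on $\psi$ and on the data of the sphere. So the two contributions from $\Sigma'$ cancel, and (7.2) holds on $B\cup Z$ for $H^1$ spinors.

Prescribing $\psi_0$ on $S_\tau$ is an elliptic chirality condition for $\hat D$, so the boundary problem is Fredholm. A solution with $\psi_0=0$ has $\mathcal W_{S_\tau}=-\int\rho|\psi_1|^2$, and $\rho>0$. By (7.2), it is parallel and vanishes on the boundary, so it is zero. Charge conjugation takes the adjoint problem to the original one.

We can therefore solve $\hat D\psi=0$ with $\psi_0=\psi_0^*$ on $S_\tau$. Completing the square in (7.1) and adding (7.2) and (7.3), we obtain
$$4\pi E+o(1)\ge\frac12\int_{S^2}\mathbf e+\int_{S_\tau}\rho|\psi_1-\psi_1^*|^2+\int_{B\cup Z}|\hat\nabla\psi|^2+\frac12\int_B(\mu-|\mathfrak J|)|\psi|^2.\tag{7.5}$$
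Each term on the right is nonnegative, and hence bounded. It remains to show that $|\psi|^2$ is essentially at least one on $B$.

**Step 3: the size of $\xi$ on $S_\tau$.** The equations of Step 1 give the identity
$$e=-\varrho\,\partial_s\Big(\frac1\lambda\Big)-\partial_s\Big(\frac{|b|^2}{\varrho\lambda}\Big).$$
The function $\lambda$ increases from $\lambda(0)=1+o(1)$, and $\varrho$ decreases from $\varrho(0)\le2R$. Hence $\int_0^\tau\lambda^2ds\le2R\lambda(\tau)$, and
$$|b(\tau)|^2\le2|b(0)|^2+4R\lambda(\tau)\,\mathbf e .$$
Integrating the identity, we find that at $s=\tau$
$$\varrho^2\Big(\frac1{\lambda(0)}-\frac1\lambda\Big)\le\varrho\,\mathbf e+\frac{|b|^2}\lambda\le cR(\mathbf e+1).$$
Also $\rho\ge1/(2R)$ on $S_\tau$. By (7.4) and (7.5), for any fixed small $\delta>0$,
$$|\xi|\ge1-\delta\quad\text{on $S_\tau$ outside a set of area at most }cR/\delta^2 .$$
On $q(X)$ we have $dA\ge\frac12r'(R)^2dS^2$. So the set of $x\in X$ with $|\xi|(q(x))<1-\delta$ has measure at most $cR/(\delta^2r'(R)^2)$. This tends to zero by hypothesis.

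**Step 4: transport to the ball.** By (3.1) and (7.5), the mean of $|\psi|^2$ over $B$ is bounded. In a nearly Euclidean frame on $B$, the connection coefficients are $o(r_1^{-3/2})$. The Poincaré and trace inequalities therefore give a bounded constant pair $\bar\psi$ such that the means of $|\psi-\bar\psi|^2$ over $B$ and over $\Sigma'$ are at most $c/r_1$.

The collar from Lemma 3.2 can be made so thin that crossing it changes $\psi$, up to parallel transport, arbitrarily little in $L^2(X)$. This is because the energy bound (7.5) does not depend on the width of the collar.

Along the ray over $x$, let $\ell$ be arclength and put
$$w(x)^2=\int r^2|\hat\nabla\psi|^2\,d\ell .$$
Since $dV\ge\frac12r^2\,d\ell\,dS^2$, we have $\int_Xw^2\le c$. Thus we can choose a ray on which $w\le c$, whose initial value is within $cr_1^{-1/2}$ of $\bar\psi$, and whose endpoint has $|\xi|\ge1-\delta$.

On $\Sigma'$, the boost between the mean curvature gauge and the normal of $\mathcal E'$ is $O(r_1)$, by (2.1). So $|\psi|\le cr_1^{1/2}$ at the start of the ray, in the norm of $\mathcal E'$. Along the ray, $d\ell=(1+o(1))\,dr/r$ and
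$$\big|\partial_\ell|\psi|\big|\le|\hat\nabla\psi|+\big(\tfrac12+o(1)\big)|\psi| .$$
Gronwall's inequality gives $|\psi|\le c\,r_1^{1/2}(r/r_1)^{3/4}$.

The symplectic form is parallel. So the change of $|\xi|$ along the ray is at most
$$c\int|\psi||\hat\nabla\psi|\,d\ell\le cw\Big(\int r^{-2}|\psi|^2\,d\ell\Big)^{1/2}\le c\,r_1^{-1/2}.$$
It follows that $|\bar\psi|^2\ge1-\delta-cr_1^{-1/2}$. By (3.1), the last term of (7.5) is at least $4\pi m'(1-\delta)-o(1)$ as $r_1\to\infty$.

These bounds do not depend on $\tau_1$. Since $s_*$ is lower semicontinuous, we may let $\tau_1$ increase to $s_*$. In the limit, the first term on the right of (7.5) is at least $4\pi\mathcal F_R$. Finally let $R\to\infty$, then $r_1\to\infty$, and then $\delta\to0$. ∎

Theorem B follows from Theorem 7.1 and Lemma 2.2, because boosting the foliation of $\mathcal E'$ changes $r'(R)$ only by a bounded factor.
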